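# The Yamabe problem on manifolds with cone edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Yamabe problem, in every dimension $n\ge3$, for metrics with cone angles less than $2\pi$ along a submanifold of codimension two, under one topological hypothesis. When the angles are equal, the hypothesis is that a meridian of the edge is not null-homotopic in the complement. We prove the strict Aubin–Schoen inequality and its rigidity statement, using a stability theorem for the singular sphere and a positive mass theorem in which the edge runs out to infinity. Without the topological hypothesis, the mass can be negative and minimizers can fail to exist.

## 1. Introduction

Let $M$ be a closed connected oriented manifold of dimension $n\ge3$. Let $\Sigma\ne\emptyset$ be a closed submanifold of codimension two, and $\beta>0$ a locally constant function on $\Sigma$. In a tubular neighbourhood use polar coordinates $(r,\theta)$ on the normal discs, with $\theta\in\mathbb R/2\pi\mathbb Z$, and coordinates $y$ on $\Sigma$.

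A tensor is *smooth up to the edge* if its coefficients in the coframe $dr,\,r\,d\theta,\,dy^i$ (or the dual frame) are smooth in $(r,\theta,y)$ up to $r=0$. An *edge metric* of angle $2\pi\beta$ is a smooth metric on $M\setminus\Sigma$ which near $\Sigma$ has the form
$$g=dr^2+\beta^2r^2d\theta^2+g_\Sigma+r\,g',$$
with $g'$ smooth up to the edge. **Except in Theorem B(ii), we assume $\beta<1$.** This class contains the feasible edge metrics of Bahuaud and Vertman [BV1] with circle fibres, for which their spectral condition is exactly $\beta<1$.

Put $a=\frac{4(n-1)}{n-2}$, $N=\frac{2n}{n-2}$, $L_g=-a\Delta+R_g$, and
$$E_g(u)=\int_{M\setminus\Sigma}(a|\nabla u|^2+R_gu^2)\,dv_g,\qquad Y(g)=\inf_{0\ne u\in H^1}\frac{E_g(u)}{\|u\|_N^2}.$$
Fix a component $\Sigma_0$ on which $\beta$ takes its minimum $\beta_0$. Set
$$\Lambda=\beta_0^{2/n}Y_n,$$
where $Y_n$ is the Yamabe constant of the round sphere.

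The flat model is $\mathbb R^n_\beta=C_\beta\times\mathbb R^{n-2}$, with $g_0=g_C+dy^2$, $g_C=dr^2+\beta^2r^2d\theta^2$ and $|x|^2=r^2+|y|^2$. The singular sphere $S^n_\beta$ is the unit sphere of $\mathbb R^{n+1}_\beta$.

### Previous results

Bahuaud and Vertman introduced the edge Yamabe flow as an approach to the Yamabe problem on such spaces [BV1], and proved convergence in the negative case [BV2]. In the positive case, Carron, Lye and Vertman [CLV] proved a concentration–compactness alternative, and convergence under a smallness assumption.

The main existence theorem is due to Akutagawa, Carron and Mazzeo [ACM]: a minimizer exists *provided* $Y(g)$ is strictly less than the local Yamabe constant. Mondello [Mo] computed this constant, which here equals $\Lambda$. These results correspond to the Yamabe–Trudinger–Aubin reduction in the smooth theory. To my knowledge, the remaining step $Y(g)<\Lambda$ has been open for general edge metrics in every dimension. Global quotients of smooth manifolds belong to the equivariant theory of Hebey and Vaugon.

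For isolated conical points, Freguglia and Malchiodi [FM] obtained the strict inequality under a generic local condition, and Viaclovsky [Vi] found examples with no solution. Akutagawa and Mondello [AM] showed that $S^n_\beta$ has no minimizer when $\beta\ge2$.

### New results

A *meridian* is an element of $\pi_1(M\setminus\Sigma)$ freely homotopic to the boundary of a normal disc, with either orientation. Its *weight* is $1-\beta$, evaluated at the centre of the disc. Our hypothesis is:

> **(T)** A meridian of $\Sigma_0$ is not a product (possibly empty) of meridians of total weight less than $1-\beta_0$.

If all angles are equal, (T) says that the meridian is nontrivial.

For arbitrary angles, (T) holds unless some map $S^2\to M$ meets $\Sigma_0$ transversally exactly once. So it holds if $\pi_2(M)=0$, or if $\Sigma_0$ is null-homologous mod 2. It holds for every knot or link in $S^n$, and for every smooth hypersurface of degree at least two in $\mathbb{CP}^m$, $m\ge2$.

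**Theorem A.** *Assume (T). For every edge metric $g$, the infimum $Y(g)$ is attained by a positive function $u$, Hölder continuous on $M$ and smooth off $\Sigma$. Thus $u^{4/(n-2)}g$ has constant scalar curvature and the same cone angles as $g$.*

*Moreover $Y(g)\le\Lambda$. Equality holds if and only if $g$ is conformal, by a positive continuous factor, to $S^n_{\beta_0}$.*

Neither (T) nor the bound on the angles can be dropped.

**Theorem B.**

*(i) Let $0<\beta_0<\beta_1\le1$. On $S^1\times S^2$ there is an edge metric, with angles $2\pi\beta_0$ and $2\pi\beta_1$ along the two circles $S^1\times\{\text{pole}\}$, for which $Y=\Lambda$ and $Y$ is not attained. If $\beta_1=1$, the metric is smooth across the second circle.*

*(ii) For every $n\ge3$ and every $\beta>1$, $Y(S^n_\beta)$ is not attained.*

For the two circles in (i), with angles below $2\pi$, Theorems A and B show that every conformal class has a minimizer **if and only if the two angles are equal**. Condition (T) is an analogue of the Troyanov–Luo–Tian condition for conical 2-spheres.

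I do not treat edges of higher codimension, convergence of the flow, or non-minimizing solutions when (T) fails.

### Method and credits

Suppose $Y(g)=\Lambda$. Sections 3 and 4 show, without using (T), that $g$ is conformally flat to high order along $\Sigma_0$. A mass is then defined at each point of $\Sigma_0$, and it is nonpositive. Sections 5 and 6 show that (T) makes it nonnegative. Vanishing of the mass at two points identifies the space.

The one deep external input is Schoen–Yau minimal slicing, stated in Section 5. It is classical for $n\le7$; for $n\ge8$ we rely on [SY2].

Several ideas are borrowed:

- correcting bubbles by the second variation, from Brendle [Br];
- using the Codazzi operator at a cone edge, from Hodgson and Kerckhoff [HK];
- smoothing edges, as in Li and Mantoulidis [LM];
- modified scalar curvature, from Gursky and LeBrun;
- compactifying an end of negative mass, from Lohkamp [Lo];
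- the variational description of mass, from Hermann and Humbert [HH].

Theorem B(i) was suggested by the physicists' picture of a cosmic string breaking on a pair of black holes.

## 2. Preliminaries

### 2.1 Admissible tensors

A function or symmetric 2-tensor is *admissible* if it is smooth up to the edge and its value at $r=0$ has the form $b(y)$, respectively $b(y)g_C+b_{ij}(y)dy^idy^j$. Differentiation shows that admissibility is preserved by coordinate changes
$$(r,\theta,y)\mapsto\big(r(\rho(y)+O(r)),\ \pm\theta+\vartheta(y)+O(r),\ \phi(y)+O(r^2)\big),\tag{2.1}$$
where $O(r^j)$ means $r^j$ times a smooth function. So the notion depends only on the normal plane bundle along $\Sigma$ and its conformal structure. An admissible metric is an edge metric after rescaling $r$.

A vector field is *admissible* if it has the form
$$\xi^i(y)\partial_{y^i}+b(y)\,r\partial_r+c(y)\partial_\theta+r^2Z,$$
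with $Z$ smooth up to the edge. Its flow has the form (2.1). Two edge metrics are *equivalent* if they are related by such flows and by positive admissible conformal factors.

An admissible tensor $h$ satisfies $|\nabla h|\le C$ and $|\nabla^2h|\le C/r$ with respect to $g_0$. Hence the curvature of an edge metric is $O(1/r)$. The homogeneous terms of the Taylor expansion of $h$ in $(r,y)$ are admissible. We say $h$ has *order $k$* if the terms of degree less than $k$ vanish. In that case
$$|h|+|x||\nabla h|\le C|x|^k.\tag{2.2}$$

### 2.2 Basic analysis

An edge metric is bi-Lipschitz to a smooth metric, so $H^1$ is the usual Sobolev space. The edge has capacity zero, so $C_c^\infty(M\setminus\Sigma)$ is dense in $H^1$. On each normal disc, $1/r\in L^{3/2}$ and $H^1\subset L^6$. Therefore
$$\int_{r<\epsilon}\frac{u^2}{r}\le C\epsilon^{1/3}\|u\|_{H^1}^2,\tag{2.3}$$
where the norm may be taken over a fixed tube.

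It follows that $H^1\to L^2(dv/r)$ is compact and that $E_g$ is continuous on $H^1$. By density, conformal covariance holds, and equivalent metrics have the same $Y$. Also, $Y(g)>0$ if and only if the lowest eigenvalue of $L_g$ is positive, if and only if $E_g$ is coercive.

A function $V=O(1/r)$ is locally the Euclidean divergence of the bounded field $(r^{-1}\int_0^rV s\,ds)\partial_r$. So $L_g$ is a divergence-form operator with bounded measurable coefficients. The local boundedness, Hölder and Harnack estimates of [GT, Chapter 8] therefore hold across $\Sigma$.

By (2.3), the usual Trudinger–Brezis–Kato iteration also applies. Thus a nonnegative Yamabe minimizer is bounded, Hölder continuous, positive, and smooth off $\Sigma$. None of this uses $\beta<1$.

For $\beta<1$, the model metric is at most the Euclidean metric $dr^2+r^2d\theta^2+dy^2$, and its volume form is $\beta$ times the Euclidean one. The Euclidean Sobolev inequality gives
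$$a\int_{\mathbb R^n_\beta}|\nabla u|^2\ge\beta^{2/n}Y_n\|u\|_N^2,\tag{2.4}$$
with equality for $U_\lambda=(\lambda^2+|x|^2)^{-(n-2)/2}$.

**Lemma 2.1** (cf. [ACM]). *We have $Y(g)\le\Lambda$. If $Y(g)<\Lambda$, then $Y(g)$ is attained.*

*Proof.* Concentrating test functions at a point of $\Sigma_0$ gives $Y\le\Lambda$. By (2.4) and a partition of unity,
$$(\Lambda-\epsilon)\|u\|_N^2\le a\|\nabla u\|_2^2+C_\epsilon\|u\|_2^2.$$
Let $u_j\rightharpoonup u$ be minimizing with $\|u_j\|_N=1$, and put $t=\|u\|_N^N$. The Brezis–Lieb lemma gives $Y\ge Yt^{2/N}+\Lambda(1-t)^{2/N}$. If $Y<\Lambda$, this forces $t=1$, and $u$ is a minimizer. ∎

### 2.3 A formula for the energy

Given a metric $\gamma$ and a trace-free symmetric endomorphism $h$, put $\gamma_h=\gamma(e^h\cdot,\cdot)$. The two metrics have the same volume form. Comparing their connections gives
$$R_{\gamma_h}=\operatorname{tr}(e^{-h}\mathrm{Ric}_\gamma)-\operatorname{div}\operatorname{div}e^{-h}+q_h(\nabla h),$$
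where $q_h$ is a quadratic form depending smoothly on $h$. If $h$ and $\nabla h$ are bounded, integration by parts and density give
$$E_{\gamma_h}(u)=\int a\langle e^{-h}\nabla u,\nabla u\rangle+\langle\operatorname{div}e^{-h},\nabla u^2\rangle+\big(\operatorname{tr}(e^{-h}\mathrm{Ric}_\gamma)+q_h(\nabla h)\big)u^2.\tag{2.5}$$

## 3. Stability of the singular sphere

In this section $n\ge4$, $\beta=\beta_0$, and $\gamma$ is the metric of $S^n_\beta$. Let $\mathcal H$ be the $H^1$-closure of the smooth trace-free symmetric tensors with compact support off the edge. By logarithmic cutoff, $\mathcal H$ contains every trace-free symmetric $h$ with $h$ and $\nabla h$ bounded. For such $h$, and $v\in H^1$, put
$$F(h,v)=E_{\gamma_h}(1+v)-\Lambda\|1+v\|_N^2,\qquad [h]=\|h\|_\infty+\|\nabla h\|_{L^n}.$$
As $[h]+\|v\|_{H^1}\to0$, we have
$$F(h,v)=Q(h,v)+o\big(\|h\|_{H^1}^2+\|v\|_{H^1}^2\big),\tag{3.1}$$
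where, with $v_{\rm av}$ the mean of $v$,
$$Q(h,v)=\int-\tfrac14|\nabla h|^2-\tfrac12|h|^2+\tfrac12|\operatorname{div}h|^2-2\langle\operatorname{div}h,dv\rangle+a\big(|dv|^2-n(v-v_{\rm av})^2\big).$$

To see this, expand (2.5) with $\mathrm{Ric}_\gamma=n-1$. The constant and linear terms of $F$ vanish. The terms of degree at least three in the energy are $O\big([h](\|h\|_{H^1}^2+\|v\|_{H^1}^2)\big)$, by Hölder's inequality with $\frac1n+\frac12+\frac1N=1$. The squared $L^N$ norm is twice differentiable at $1$. For $h$ supported off the edge, $Q(h,0)$ is the classical second-order term of the total scalar curvature [Be, Chapter 4]. That identity extends to $\mathcal H$ by continuity.

Let $W'$ be the linearized Weyl tensor, of type $(3,1)$. As an operator on endomorphisms it is conformally invariant. It annihilates
$$\mathcal LX=\mathrm{Lie}_X\gamma-\tfrac2n(\operatorname{div}X)\gamma.$$
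Define
$$\|h\|_W=\sup\Big\{\int\langle W'(h),\Phi\rangle:\ \Phi\in C_c^\infty\text{ off the edge},\ \|\Phi\|_{H^1}\le1\Big\}.$$

**Proposition 3.1.** *There are $c,C>0$ such that for each $h\in\mathcal H$ there is $v\in H^1$ with*
$$\|v\|_{H^1}\le C\|h\|_{H^1},\qquad Q(h,v)\le-c\|h\|_W^2.$$

The difficulty is that the transverse traceless (TT) part of $h$ need not lie in $H^1$. We work in an explicit class of tensors in which all boundary terms can be read off.

*Proof.* We complexify, extend quadratic forms as Hermitian forms, and decompose into Fourier modes in $\theta$.

**Step 1: a class of tensors.** Write points of $\mathbb R^{n+1}_\beta$ as $x=(z,y)$, where $z=re^{i\beta\theta}$ is a multivalued flat coordinate. Fix an integer $m\ge1$ and put $\nu=m/\beta>1$. Then $z^\nu$, $\zeta=dz/z$ and $\zeta'=z\,d\bar z$ are single-valued.

Consider finite sums of tensors
$$z^\nu P(r^2,y)\,\omega_1\otimes\dots\otimes\omega_j,$$
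with $P$ a polynomial and each $\omega_l\in\{\zeta,\zeta',dy^i\}$. We have
$$dz^\nu=\nu z^\nu\zeta,\quad d(r^2)=r^2\zeta+\zeta',\quad\nabla\zeta=-\zeta\otimes\zeta,\quad\nabla\zeta'=\zeta\otimes\zeta',\quad g_0=\zeta\zeta'+dy^2.$$
So this class is closed under differentiation, contraction, and multiplication by $g_0$ or $d|x|^2$.

Let $\mathcal P_m$ consist of the pullbacks of these tensors to the sphere. We regard tensors on the sphere as ambient tensors annihilated by $x$. The projection $I-x\otimes x$ preserves the class, so $\mathcal P_m$ is closed under covariant differentiation, contraction, and multiplication by $\gamma$.

On the sphere $r^2=1-|y|^2$. Thus a component with $p$ indices $z$ and $q$ indices $\bar z$ lies in
$$\mathcal F_s=z^s\,\mathbb C[y],\qquad s=\nu-p+q,\tag{3.2}$$
and is $O(r^s)$.

**Step 2: the spectrum.** Let $s>-1$. If $P(y)$ is homogeneous of degree $j$, then on the sphere
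$$-\Delta(z^sP)=(s+j)(s+j+n-1)z^sP-z^s\Delta_yP.$$
So each element of $\mathcal F_s$ is a finite sum of eigenfunctions of $-\Delta$, with eigenvalues at least $s(s+n-1)$. Also $\Delta$ is symmetric on $\mathcal F_s\subset L^2$. Indeed $\langle\nabla y^i,\nabla r\rangle=-y^ir$, so the boundary term in Green's symmetric identity at $r=\epsilon$ is $O(\epsilon^{2s+2})$.

The operator $\nabla^*\nabla+1$ preserves coclosed 1-forms, and $\nabla^*\nabla+2$ preserves TT tensors. By the Gauss formula, each acts on the ambient components of such tensors as the scalar operator $-\Delta$. Hence coclosed forms and TT tensors in $\mathcal P_m$ are finite orthogonal sums of eigentensors of the same kind.

All these eigenvalues are at least $\nu(\nu+n-1)$, which exceeds $n$. For a smaller eigenvalue, every component with $s\ge\nu$ would vanish. For a 1-form $\xi$ this leaves only $\xi_z$, which vanishes because $\xi(x)=0$. For a TT tensor $\tau$ it leaves $\tau_{zy^i}$ and $\tau_{zz}$, which vanish in turn because $\tau(x,\cdot)=0$.

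**Step 3: one Fourier mode.** In curvature one we have the pointwise identities
$$\begin{aligned}
(\nabla^*\nabla+2)\mathcal LX&=\mathcal L(\nabla^*\nabla+1-n)X,\\
\operatorname{div}\mathcal LX&=-(\nabla^*\nabla+1-n)X+\tfrac{n-2}n\,d\operatorname{div}X,\\
\operatorname{div}\operatorname{div}\mathcal LX&=\tfrac{2(n-1)}n(\Delta+n)\operatorname{div}X.
\end{aligned}\tag{3.3}$$
In particular $\operatorname{div}\mathcal L\,df=\frac{2(n-1)}n\,d(\Delta+n)f$.

Let $h\in r^4\mathcal P_m$ be symmetric and trace-free. By Step 2 we can split $\operatorname{div}h$ into an exact form and a coclosed form in $\mathcal P_m$. We can then solve $\operatorname{div}\mathcal LX=\operatorname{div}h$ in $\mathcal P_m$, one part at a time. Thus
$$h=\tau+\mathcal LX,\qquad\tau\in\mathcal P_m\text{ a TT tensor}.$$
Put $v=\frac{n-2}{2n}\operatorname{div}X$, which has mean zero. Since $h=O(r^{\nu+2})$ and $v=O(r^\nu)$, integration by parts gives $Q(h,v)=\int\langle A,h\rangle+B\bar v$, where
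$$A=-\tfrac14(\nabla^*\nabla+2)h-\tfrac14\mathcal L\operatorname{div}h+\tfrac12\mathcal L\,dv,\qquad B=\operatorname{div}\operatorname{div}h-a(\Delta+n)v.$$
By (3.3), $A=-\frac14(\nabla^*\nabla+2)\tau$ and $B=0$.

The TT tensor $A$ is orthogonal to $\mathcal LX$, because the boundary term is
$$O(\epsilon\cdot\epsilon^{\nu-2}\cdot\epsilon^{\nu-1})=O(\epsilon^{2\nu-2}),$$
which tends to zero since $\nu>1$. Therefore
$$-4Q(h,v)=\int\langle(\nabla^*\nabla+2)\tau,\tau\rangle\ge2\|\tau\|_2^2.\tag{3.4}$$

Next put $T_{IJK}=\nabla_I\tau_{JK}-\nabla_J\tau_{IK}$. Then $\nabla^IT_{IJK}=-(\nabla^*\nabla+n)\tau_{JK}$. Pair this with $\tau$ and integrate over $r>\epsilon$. The boundary integrand involves only the products $T_{IJK}\overline{\tau_{JK}}$ with $I\in\{z,\bar z\}$. By (3.2), each is $O(r^{2\nu-3})$:

- If $JK\ne zz$, then $\tau_{JK}=O(r^{\nu-1})$ and $T_{IJK}=O(r^{\nu-2})$.
- If $JK=zz$, then $\tau_{zz}=O(r^{\nu-2})$, while $T_{zzz}=0$ and $T_{\bar zzz}=O(r^{\nu-1})$.

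So the boundary term again tends to zero, and $\frac12\|T\|_2^2=\int\langle(\nabla^*\nabla+n)\tau,\tau\rangle$. With (3.4), this gives
$$\|T\|_2^2+\|\tau\|_2^2\le-C(n)\,Q(h,v).\tag{3.5}$$

Finally, $B=0$ gives $a(\|dv\|_2^2-n\|v\|_2^2)=\int\langle\operatorname{div}h,dv\rangle$. Since $\nu\ge1/\beta$, Step 2 yields
$$\|v\|_{H^1}\le C(n,\beta)\|h\|_{H^1}.\tag{3.6}$$

**Step 4: summation.** A smooth rotation-invariant $h$ supported off the edge can be regarded as an invariant tensor on the round sphere. There, take the usual decomposition $h=\tau+\mathcal LX$, with $X$ orthogonal to the conformal Killing fields. Then $X$ is invariant, and $v=\frac{n-2}{2n}\operatorname{div}X$ is orthogonal to constants and first spherical harmonics. So (3.4)–(3.6) hold for $m=0$. Negative modes are obtained by conjugation.

Distinct modes are orthogonal for all the forms involved, so (3.5) and (3.6) hold for finite sums. By the formula for linearized curvature, $W'(h)=W'(\tau)$ is a linear expression in $\nabla T$ and $\tau$ with parallel coefficients. Hence $\|h\|_W\le C(\|T\|_2+\|\tau\|_2)$. This proves the proposition for finite sums.

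These sums are dense in $\mathcal H$. Indeed, a compactly supported tensor of mode $m\ge1$ has the form in Step 1, with the polynomials replaced by functions $f\in C_c^\infty(\{|y|<1\})$. Approximate $f/r^4$ in $C^1$ by polynomials, and take the tangential symmetric trace-free part. Since $v$ depends linearly on $h$, and $Q$ and $\|\cdot\|_W$ are $H^1$-continuous, the proposition follows. ∎

## 4. Equality forces flatness along the edge

**Lemma 4.1.** *Let $n\ge4$. Let $H$ be an admissible trace-free tensor on $\mathbb R^n_\beta$, homogeneous of degree $k\ge1$, with $W'(H)=0$. Then $H=\mathcal LX$ for an admissible vector field $X$ whose coefficients are homogeneous of degree $k+1$.*

*Proof.* The linearized Weyl–Schouten theorem [GG] says that, on a flat manifold of dimension at least four, $W'(H)=0$ implies that $H=\mathcal LX$ locally. Local conformal Killing fields continue uniquely along paths. So $X$ exists on the universal cover of the regular set, and is unique modulo the conformal algebra
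$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1.$$
The summands are the translations, the rotations and dilation, and the special conformal fields. They are the eigenspaces of $D=[x\cdot\partial,\ \cdot\,]$.

The deck transformation $t$ acts by a rotation through $2\pi\beta$, so $\mathfrak g=\ker(t-1)\oplus\operatorname{im}(t-1)$. The $t$-fixed part of $\mathfrak g_0$ lies in
$$\mathfrak l=\operatorname{span}\{r\partial_r,\ \partial_\theta,\ y^i\partial_{y^j}\}.$$
Also, each $\partial_{y^i}$ is injective on $\mathfrak g_1=\{2\langle b,x\rangle x-|x|^2b\}$.

For $|\alpha|=k$, the tensor $\partial_y^\alpha H$ is admissible of degree zero, so it lies in $\mathcal L(\mathfrak l)$. Hence
$$\partial_y^\alpha X\in\mathfrak l+\mathfrak g\qquad(|\alpha|=k).\tag{4.1}$$

*We can make $X$ homogeneous.* The field $K=(D-k)X$ lies in $\mathfrak g$. By adding an element of $\mathfrak g$ to $X$, we arrange that $K=0$ if $k\ge2$, and that $K\in\mathfrak g_1$ if $k=1$. In the second case, $\partial_{y^i}K=D\partial_{y^i}X$ lies in $\mathfrak g_0$, and by (4.1) also in $\mathfrak g_{-1}\oplus\mathfrak g_1$. So it vanishes, and $K=0$.

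*We can make $X$ single-valued.* The field $K'=(t-1)X\in\mathfrak g$ satisfies $DK'=kK'$, so it vanishes if $k\ge2$. If $k=1$, add an element of $\mathfrak g_1$ to $X$ so that $tK'=K'$. Then $\partial_{y^i}K'$ is $t$-fixed, and by (4.1) it lies in $(t-1)\mathfrak g$. So it vanishes, and $K'=0$.

Now (4.1) improves to $\partial_y^\alpha X\in\mathfrak l$. Thus $X$ is a polynomial in $y$, and by homogeneity
$$X=\sum_{|\alpha|\le k+1}y^\alpha r^{k+1-|\alpha|}X_\alpha(\theta).$$
For $|\alpha|=k+1$, $X_\alpha$ is a constant combination of the $\partial_{y^i}$. For $|\alpha|=k$, $rX_\alpha$ is a constant combination of $r\partial_r$ and $\partial_\theta$. The other terms contain the factor $r^2$. So $X$ is admissible. ∎

We say that $g$ is *flat to order $k$ at $p$* if, near $p$, $g=(g_0)_h$ with $h$ admissible, trace-free and of order $k$.

**Proposition 4.2.** *Suppose $Y(g)=\Lambda$, and let $p\in\Sigma_0$. Then $g$ is equivalent, by an equivalence fixing $p$, to a metric that is flat at $p$ to some order $k>\frac{n-2}2$.*

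*Proof.* Choose coordinates with $g=g_0+O(|x|)$, and normalize the volume form by a conformal factor. This gives flatness to order $1$, which suffices if $n=3$.

Suppose $g$ is flat to order $k$, with $1\le k\le\frac{n-2}2$. Let $H$ be the term of degree $k$ in $h$. If $W'(H)=0$, cut off the field $X$ of Lemma 4.1 by a function of $|x|$, and pull $g$ back by its flow at time $-1$. The result is $g_0+H-\mathrm{Lie}_Xg_0+O(|x|^{k+1})$. Normalizing the volume form gives flatness to order $k+1$. By induction, it suffices to rule out $W'(H)\ne0$.

Use stereographic coordinates, so that $\gamma=\Omega^2g_0$ with $\Omega=2/(1+|x|^2)$. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\delta$, and $\lambda$ small depending on $\delta$, define$$h_\lambda(x)=\chi(\lambda|x|/\delta)\,h(\lambda x),\qquad
e_\lambda=\begin{cases}\lambda^{2k},&2k<n-2,\\ \lambda^{2k}\log(1/\lambda),&2k=n-2.\end{cases}$$
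Below, $c$ and $C$ are independent of $\delta$ and $\lambda$. From (2.2) and $|\nabla\log\Omega|\le2/|x|$,
$$[h_\lambda]\le C\delta,\qquad\|h_\lambda\|_{H^1}^2\le C\lambda^{2k}\int_{|x|<2\delta/\lambda}|x|^{2k-2}\Omega^{n-2}\,dv_{g_0}\le Ce_\lambda.\tag{4.2}$$

*Claim: $\|h_\lambda\|_W^2\ge ce_\lambda$.* Choose $\Psi_0$, compactly supported in the regular part of $\{1<|x|<2\}$, with $\int\langle W'(H),\Psi_0\rangle\,dv_{g_0}=1$. Put
$$\Psi_j(x)=2^{-j(n+k-2)}\Psi_0(2^{-j}x),\qquad\Phi_j=\Omega^{n-4}\Psi_j.$$
The $\Phi_j$ have disjoint supports. For $1\le2^j\le\lambda^{-1/2}$, conformal invariance and scaling give
$$\int\langle W'(h_\lambda),\Phi_j\rangle_\gamma\,dv_\gamma=\lambda^k\big(1+O(2^j\lambda)\big),\qquad\|\Phi_j\|_{H^1(\gamma)}^2\le C\,2^{j(n-2-2k)}.$$
If $2k<n-2$, test with $\Phi_0$. If $2k=n-2$, test with the sum of all these $\Phi_j$. The claim follows.

Proposition 3.1, together with (3.1) and (4.2), now gives $v$ such that, for small $\delta$ and $\lambda$,
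$$\|v\|_{H^1}^2\le Ce_\lambda,\qquad F(h_\lambda,v)\le-ce_\lambda.\tag{4.3}$$

We next bound $F$ from below using $Y(g)=\Lambda$. Write $u=1+v$ and $E=E_{\gamma_{h_\lambda}}$. Let $\vartheta$ rise from $0$ to $\pi/2$, linearly in $\log|x|$, on $\delta^2/\lambda\le|x|\le\delta/\lambda$, and be constant on either side. Then $\|\nabla\vartheta\|_{L^n}\le C|\log\delta|^{-(n-1)/n}$. For $u_1=u\cos\vartheta$ and $u_2=u\sin\vartheta$,
$$E(u)=E(u_1)+E(u_2)-a\int|\nabla\vartheta|^2u^2,\qquad\|u\|_N^2\le\|u_1\|_N^2+\|u_2\|_N^2.\tag{4.4}$$

On the support of $u_1$, the metric $\gamma_{h_\lambda}$ is conformal to a piece of $(M,g)$. Hence $E(u_1)\ge\Lambda\|u_1\|_N^2$. By (2.5), (4.2) and (2.4), we have $E(u_2)\ge(1-C\delta)\Lambda\|u_2\|_N^2$. Therefore, with $\eta(\delta)\to0$ as $\delta\to0$,
$$F(h_\lambda,v)\ge-\eta(\delta)\,\|u\|^2_{L^N(\{|x|\ge\delta^2/\lambda\})}\ge-C\eta(\delta)e_\lambda-C_\delta\lambda^{n-2}.$$
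Fix $\delta$ small and let $\lambda\to0$. Since $\lambda^{n-2}=o(e_\lambda)$, this contradicts (4.3). ∎

## 5. Spheres of small weight

We use the following case of minimal slicing.

**Slicing theorem (Schoen–Yau).** *Let $X^n$ be a closed oriented smooth Riemannian manifold with $R_X>0$, and let $f:X\to\mathbb T^{n-2}\times S^2$ have nonzero degree. Then there is a smooth closed connected oriented surface $S\subset X$ on which $\mathrm{pr}_2\circ f$ has nonzero degree. There are also positive functions $u_1,\dots,u_{n-2}$ on $S$ such that the scalar curvature $\hat R$ of $g|_S+\sum u_j^2dt_j^2$ satisfies*
$$\hat R\ge R_X-\tfrac14\sum_j|\nabla\log u_j|^2.$$

For $n\le7$ this is the classical iterated construction of minimal hypersurfaces [SY1], [GL], and the last term is not needed. For general $n$, it is the case of 2-slicings in [SY2, §2]. The existence theorem there supplies the slicing. The codimension-three bound on singular sets makes the bottom leaf smooth. The scalar curvature formula for that leaf gives the inequality.

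With $\varphi=\sum\log u_j$, one has
$$\hat R=2K_S-2\Delta\varphi-|\nabla\varphi|^2-\sum_j|\nabla\log u_j|^2.$$
By Gauss–Bonnet, $S$ is therefore a sphere, and
$$\int_SR_X\,dA\le8\pi.\tag{5.1}$$

The *weight* of a surface transverse to an edge is the sum of $1-\beta$ over its intersection points, counted without signs.

**Proposition 5.1.** *Let $g$ be an edge metric on a closed connected oriented manifold $X$, with edge $\Gamma$, angles less than $2\pi$, and $Y(g)>0$. Let $f:X\to\mathbb T^{n-2}\times S^2$ have nonzero degree. Then there is a sphere transverse to $\Gamma$, of weight less than $2$, on which $\mathrm{pr}_2\circ f$ has nonzero degree.*

*Proof.* We smooth the edge so that its curvature becomes the density of a random displacement of $\Gamma$.

**Step 1: smoothing.** Embed the normal bundle $\mathcal N$ isometrically in $\Gamma\times\mathbb R^q$. Let $\pi_y:\mathbb R^q\to\mathcal N_y$ be the orthogonal projection. Take a smooth radial probability density $\varrho$, compactly supported in the open unit ball of $\mathbb R^q$. Let $\varrho_2$ be its marginal on a 2-plane.

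On $\mathbb R^2$ put
$$\sigma=e^{2\phi}|dw|^2,\qquad\phi=-(1-\beta)\,\varrho_2*\log|\cdot|.$$
The Gauss curvature of $\sigma$ is
$$K=2\pi(1-\beta)e^{-2\phi}\varrho_2\ge0.\tag{5.2}$$
For $|w|\ge1$, $\sigma$ is the cone $C_\beta$, with radial distance $|w|^\beta/\beta$.

Choose a radial diffeomorphism $\Theta$ of $\mathbb R^2$ with $|\Theta(w)|=|w|^\beta/\beta$ for $|w|\ge1$. Label the normal vector $\epsilon\Theta(w)$ at $y$ by $(w,y)$. Using a metric connection on $\mathcal N$, form the metric
$$\epsilon^2e^{2\phi}|Dw|^2+g_\Gamma.$$
Its fibres are totally geodesic, and its scalar curvature is $2\epsilon^{-2}K+O(1)$. For $r\ge\epsilon/\beta$ it equals a fixed edge metric $g_1$, and $(g-g_1)/r$ is smooth up to the edge.

Add $(1-\chi(\beta r/\epsilon))(g-g_1)$ to this metric. We obtain smooth metrics $g_\epsilon$ on $X$, uniformly bi-Lipschitz to $g$, and equal to $g$ for $r\ge2\epsilon/\beta$. In the remaining tube,
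$$R_{g_\epsilon}=2\epsilon^{-2}K+O(1/\epsilon).\tag{5.3}$$

**Step 2: counting intersections.** For $v\in\mathbb R^q$ with $|v|<1$, let $\Gamma_v=\{w=\pi_yv\}$. This is ambiently isotopic to $\Gamma$. We claim that, for every closed surface $S$,
$$\int\operatorname{weight}(S\cap\Gamma_v)\,\varrho(v)\,dv\le\frac1{2\pi}\int_S\kappa_\epsilon\,dA_{g_\epsilon},\qquad\kappa_\epsilon=(1+C\epsilon)\epsilon^{-2}K,\tag{5.4}$$
with $C$ independent of $S$ and $\epsilon$.

Take local orthonormal frames $O(y)$ adapted to $\mathcal N\oplus\mathcal N^\perp$. The pairs $(x,v)$ with $x\in S\cap\Gamma_v$ are parametrized by $x\in S$ and $v'\in\mathbb R^{q-2}$, through
$$v=O(y(x))\,(w(x),v').$$
Where $|v|\le1$, the Jacobian of $(x,v')\mapsto v$ is the determinant of a map $dw+O(1)\,dy:T_xS\to\mathbb R^2$. This map has norm at most $\epsilon^{-1}e^{-\phi}+C$. The area formula, integration in $v'$, and (5.2) give (5.4). By Sard's theorem, $S$ is transverse to $\Gamma_v$ for almost every $v$.

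**Step 3: a conformal change.** For small $\epsilon$, the operator $L_{g_\epsilon}-2\kappa_\epsilon$ is positive. Indeed, by (5.3) its potential is bounded in absolute value by $C/r$, uniformly in $\epsilon$.

If positivity failed along a sequence $\epsilon\to0$, the normalized first eigenfunctions would be bounded in $H^1$, by (2.3). A subsequence would converge weakly in $H^1$, and strongly in $L^2(dv/r)$, to some $u\ne0$. Lower semicontinuity on compact subsets of $X\setminus\Gamma$ would give $E_g(u)\le0$, a contradiction.

Fix such an $\epsilon$, let $u>0$ be the first eigenfunction, and put $\tilde g=u^{4/(n-2)}g_\epsilon$. On every surface,
$$R_{\tilde g}\,dA_{\tilde g}>2\kappa_\epsilon\,dA_{g_\epsilon}\ge0.$$
Apply the slicing theorem to $\tilde g$. By (5.1), the resulting sphere satisfies $\int_S\kappa_\epsilon\,dA_{g_\epsilon}<4\pi$. By (5.4), it meets some $\Gamma_v$ transversally with weight less than $2$. Now move $\Gamma_v$ back to $\Gamma$ by an ambient isotopy. ∎

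## 6. A positive mass theorem along the edge

In this section $Y(g)>0$, and $g$ is flat at $p\in\Sigma_0$ to an order $k>\frac{n-2}2$. We write $\beta=\beta_0$. Let $\xi$ be a radial cutoff supported in the chart and equal to $1$ near $p$.

**Lemma 6.1.** *For bounded $v\in H^1$ vanishing near $p$, the limit*
$$J_g(v)=\lim_{\lambda\to0}\Big(E_g(\xi U_\lambda+v)-\Lambda\|\xi U_\lambda+v\|_N^2\Big)\tag{6.1}$$
*exists. It equals $c_g+2\ell_g(v)+E_g(v)$, where $c_g$ is a constant and $\ell_g$ extends to a bounded linear functional on $H^1$.*

*Let $g_\rho$ be obtained by replacing $h$ with $(1-\chi(|x|/\rho))h$. Then $c_{g_\rho}$, $\ell_{g_\rho}$ and $E_{g_\rho}$ converge in norm to $c_g$, $\ell_g$ and $E_g$ as $\rho\to0$.*

*Proof.* Near $p$ the volume forms of $g$ and $g_0$ agree. So $\|\xi U_\lambda+v\|_N^N$ differs by $O(1)$ from $\int_{\mathbb R^n_\beta}U_\lambda^N=c\lambda^{-n}$. Hence
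$$\Lambda\|\xi U_\lambda+v\|_N^2=a\int_{\mathbb R^n_\beta}|\nabla U_\lambda|^2+O(\lambda^2).$$
The expression in (6.1) is therefore
$$(E_g-E_{g_0})(\xi U_\lambda)+a\int_{\mathbb R^n_\beta}\big(|\nabla(\xi U_\lambda)|^2-|\nabla U_\lambda|^2\big)+2E_g(\xi U_\lambda,v)+E_g(v)+o(1).$$
All terms but the first clearly converge.

By (2.5), the part of the first term that is linear in $h$ equals
$$\int\langle h,\ \nabla^2(u^2)-a\,du\otimes du\rangle,\qquad u=\xi U_\lambda.$$
For $u=U_\lambda$, the tensor $\nabla^2(u^2)-a\,du\otimes du$ is a multiple of $g_0$. So this integrand vanishes on a fixed neighbourhood of $p$. By (2.2), the nonlinear part has integrand bounded by $C|x|^{2k+2-2n}$, uniformly in $\lambda$ and $\rho$. This is integrable because $2k>n-2$. Dominated convergence gives the existence of $c_g$, and also $c_{g_\rho}\to c_g$.

Next, $\ell_g(v)=E_g(\xi U_0,v)$. By (2.5), this differs from $-a\int v\,\Delta_{g_0}(\xi U_0)$ by an integral with integrand at most
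$$C|x|^{k+1-n}\big(|\nabla v|+|v|/|x|\big).$$
Since $|x|^{k+1-n}\in L^2_{\rm loc}$, Hardy's inequality gives the assertions about $\ell_g$. The convergence of $E_{g_\rho}$ follows from (2.5) and Hardy's inequality in the same way. ∎

Extend $J_g$ to $H^1$ by continuity, and define the **mass**
$$\mathfrak m(g)=-\min_{H^1}J_g.$$
Changing $\xi$ only translates the variable $v$, so the mass does not depend on $\xi$.

Let $v_g$ be the minimizer, and put $G=\xi U_0+v_g$. Then $L_gG=0$ weakly on $M\setminus\{p\}$. Since $v_g\in L^N$, the functions $s^{n-2}G(sx)$ converge to $|x|^{2-n}$ in $L^N$ on annuli as $s\to0$. The Hölder estimate makes this convergence uniform, so
$$|x|^{n-2}G\to1\quad\text{at }p.\tag{6.2}$$
Testing with the negative part of $G$ shows that $G\ge0$. Harnack's inequality then gives $G>0$.

**Theorem 6.2.** *Assume (T). Then $\mathfrak m(g)\ge0$. If $\mathfrak m(g)=0$, then $G^{4/(n-2)}g$ is Ricci-flat on $M\setminus\Sigma$.*

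*Proof.* By Lemma 6.1 and coercivity, $\mathfrak m(g_\rho)\to\mathfrak m(g)$. So for the inequality we may assume that $g=g_0$ on the support of $\xi$.

**Step 1: the mass is the constant term of $G$.** Put $f_0=-a\Delta(\xi U_0)$, computed away from $p$. Then
$$c_g=\int f_0\,\xi U_0,\qquad\ell_g(v)=\int f_0v,\qquad L_gv_g=-f_0.$$
So $\min J_g=\int f_0G$. The function $v_g$ is continuous, and harmonic near $p$. Green's formula, applied to $\xi U_0$ and the spherical mean of $v_g$, gives
$$\mathfrak m(g)=a(n-2)\beta|S^{n-1}|\,v_g(p).$$
Suppose, for a contradiction, that $v_g(p)<0$.

**Step 2: a supersolution that is constant at infinity.** Choose a positive admissible function $\omega$ on $M\setminus\{p\}$, equal to $|x|^{2-n}$ near $p$. Put $\bar g=\omega^{4/(n-2)}g$. By inversion, the end of $\bar g$ is isometric to the exterior of a ball in $\mathbb R^n_\beta$.

The function $\phi=G/\omega$ solves $L_{\bar g}\phi=0$. On a small punctured ball $0<|x|\le\rho$ it is $\bar g$-harmonic and less than $1$, and it tends to $1$ at $p$. Choose $\eta>0$ with $\phi<1-3\eta$ on $|x|=\rho$.

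Let $\Psi$ be smooth, concave and nondecreasing, with $\Psi(t)=t$ for $t\le1-2\eta$ and $\Psi$ constant for $t\ge1-\eta$. Put $\psi=\Psi(\phi)$ in the ball and $\psi=\phi$ outside. Then $\psi$ is positive and constant near infinity. Weakly, $L_{\bar g}\psi$ vanishes outside the ball, and inside it
$$L_{\bar g}\psi=-a\Psi''(\phi)|\nabla\phi|^2\ge0.$$
The right side is not identically zero.

**Step 3: closing the end.** Let $P\cong S^2$ be the double of a large Euclidean triangle with vertices $o,o',o''$ and angles
$$\pi\beta,\qquad\tfrac\pi2(1-\beta),\qquad\tfrac\pi2(1-\beta).$$
For a large flat torus, $\mathbb T^{n-2}\times P$ contains a large ball of $\mathbb R^n_\beta$ centred on $\mathbb T^{n-2}\times\{o\}$. Replace this ball by the corresponding compact part of $(M\setminus\{p\},\bar g)$.

This gives an edge metric on $X=M\#(\mathbb T^{n-2}\times S^2)$. Its edge consists of
$$\Sigma_X=\Sigma\,\#\,(\mathbb T^{n-2}\times\{o\}),\qquad\Sigma'=\mathbb T^{n-2}\times\{o'\},\qquad\Sigma''=\mathbb T^{n-2}\times\{o''\}.$$
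The last two have weight $(1+\beta)/2$ each.

Extend $\psi$ to $X$ by its constant value. It is a positive supersolution and not a solution. Pairing it with the positive first eigenfunction shows that the conformal Laplacian of $X$ has positive lowest eigenvalue.

**Step 4: contradiction with (T).** Apply Proposition 5.1 to the map $X\to\mathbb T^{n-2}\times S^2$ that collapses the $M$-summand. The resulting sphere $S$ has the same nonzero intersection number with $\Sigma'$ and $\Sigma''$. So it meets them in $j'\ge1$ and $j''\ge1$ points, with $j'\equiv j''\pmod2$.

Each such point has weight greater than $1/2$, and the total weight is less than $2$. Hence $j'=j''=1$. The points of $S\cap\Sigma_X$ therefore have total weight less than
$$2-(1+\beta)=1-\beta.$$

By van Kampen's theorem,
$$\pi_1\big(X\setminus(\Sigma_X\cup\Sigma')\big)=\pi_1(M\setminus\Sigma)*_{\mathbb Z}(\mathbb Z^{n-2}\times\mathbb Z),$$
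where the pushout identifies a meridian of $\Sigma_0$ with the generator of the last factor. Killing $\mathbb Z^{n-2}$ defines a homomorphism to $\pi_1(M\setminus\Sigma)$. It takes meridians of $\Sigma_X$ to meridians of the same weight, and a meridian of $\Sigma'$ to a meridian of $\Sigma_0$.

The punctured sphere $S\setminus(\Sigma_X\cup\Sigma')$ now expresses a meridian of $\Sigma_0$ as a product of meridians of total weight less than $1-\beta$. This contradicts (T). So $\mathfrak m(g)\ge0$.

**Step 5: zero mass.** Return to general $g$, and suppose $\mathfrak m(g)=0$. Let $g_t$ be a smooth variation compactly supported off $\Sigma$, and choose $\xi$ to vanish on its support. Then only the coercive form $E_{g_t}$ varies in $J_{g_t}$. So $\mathfrak m(g_t)$ is smooth in $t$, and by the inequality it has a minimum at $t=0$.

Put $\hat g_t=G^{4/(n-2)}g_t$. Conformal covariance and the first variation of total scalar curvature give
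$$0=\frac d{dt}\Big|_0\mathfrak m(g_t)=-\frac d{dt}\Big|_0E_{g_t}(v_g)=\int\Big\langle\mathrm{Ric}_{\hat g_0}-\tfrac12R_{\hat g_0}\hat g_0,\ \frac{d\hat g_t}{dt}\Big|_0\Big\rangle\,dv_{\hat g_0}.$$
The variation is arbitrary, so $\hat g_0$ is Ricci-flat. ∎

## 7. Proof of Theorem A

By Lemma 2.1 and Section 2.2, it remains to treat the case $Y(g)=\Lambda$.

Fix $p\in\Sigma_0$ and normalize $g$ by Proposition 4.2. Since $Y(g)=\Lambda$, (6.1) gives $J_g\ge0$, that is, $\mathfrak m\le0$. Theorem 6.2 then gives $\mathfrak m=0$.

Return to the original metric. For **every** $p\in\Sigma_0$ we now have a positive solution $G_p$ of $L_gG_p=0$ on $M\setminus\{p\}$ such that $G_p^{4/(n-2)}g$ is Ricci-flat. By (6.2), $G_p$ is comparable to $d(p,\cdot)^{2-n}$.

**Step 1: a homothetic vector field.** Choose distinct $p,q\in\Sigma_0$, which is possible since $\dim\Sigma_0\ge1$. Put
$$\sigma=G_p^{-2/(n-2)},\qquad\hat g=\sigma^{-2}g,\qquad w=(G_p/G_q)^{2/(n-2)}.$$
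Then $w$ is continuous and proper on $M\setminus\{p\}$, and vanishes only at $q$. Both $\hat g$ and $w^{-2}\hat g$ are Ricci-flat. We use the formula
$$\mathrm{Ric}_{w^{-2}\hat g}=\mathrm{Ric}_{\hat g}+(n-2)\frac{\nabla^2w}w+\Big(\frac{\Delta w}w-(n-1)\frac{|\nabla w|^2}{w^2}\Big)\hat g.\tag{7.1}$$
It gives $\nabla^2w=c\hat g$ and $|\nabla w|^2=2cw$ for some function $c$. Differentiating the second equation shows that $c$ is constant. It is positive because $w$ is not constant.

Rescale $w$ so that $c=2$, and put $Z=\frac12\nabla^{\hat g}w$. Then
$$\nabla^{\hat g}Z=\mathrm{Id},\qquad|Z|_{\hat g}^2=w,\qquad Zw=2w.$$

**Step 2: $Z$ is complete on $M\setminus\Sigma$.** Since $Zw=2w$, an orbit stays in a compact subset of $M\setminus\{p,q\}$ during any finite time. We work near the edge in such a set.

Hölder continuity of $G_p$, with interior estimates on balls of radius comparable to $r$, gives $|\nabla\sigma|\le Cr^{\alpha-1}$ for some $\alpha>0$. Formula (7.1), applied to $g$ and $\sigma$, gives
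$$|\nabla^2\sigma|\le C/r+C|\nabla\sigma|^2\le C/r+Cr^{\alpha-1}|\nabla\sigma|.$$
Gronwall's inequality along radial lines improves the gradient bound to $|\nabla\sigma|\le C|\log r|$.

So the connections of $\hat g$ and of the local flat model differ by $O(|\log r|)$. Since $Z$ is bounded, $|\nabla^{g_0}Z|\le C|\log r|$.

Flat parallel transport around a circle of radius $r$ rotates the normal plane through $2\pi\beta\notin2\pi\mathbb Z$. Since $Z$ is single-valued, its normal component is $O(r|\log r|)$. Thus $|\dot r|\le Cr|\log r|$ along orbits, and no orbit reaches the edge in finite time.

**Step 3: identification.** The metric completion of $(M\setminus\Sigma,\hat g)$ is the proper length space $M\setminus\{p\}$. The flow of $Z$ multiplies $\hat g$ by $e^{2t}$, so it extends to homotheties of the completion fixing $q$.

The pointed space is therefore isometric to all its rescalings, and hence to its tangent cone at $q$. That cone is $\mathbb R^n_{\beta_0}$. The isometry preserves regular sets, because tangent cones detect them, and it is smooth there.

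We have $|\nabla\sqrt w|=1$, and a backward orbit tends to $q$ with length $\sqrt w$. So $w=|x|^2$ in the model. Hence
$$\frac4{(1+w)^2}\,\hat g=\frac4{(\sigma+\sigma w)^2}\,g=:u^{4/(n-2)}g$$
is the metric of $S^n_{\beta_0}$. Since $\sigma w$ is a positive multiple of $G_q^{-2/(n-2)}$, the function $u$ is positive and continuous on all of $M$.

Off $\Sigma$ it satisfies $L_gu=n(n-1)u^{N-1}$. Since $u$ is bounded, the Caccioppoli inequality with logarithmic cutoffs gives $u\in H^1$. By density the equation holds weakly on $M$. The Yamabe quotient of $u$ is then
$$n(n-1)\operatorname{Vol}(S^n_{\beta_0})^{2/n}=\Lambda.$$
So $u$ is a minimizer.

Conversely, suppose $g$ is conformal to $S^n_{\beta_0}$. Conformal covariance on $C_c^\infty(M\setminus\Sigma)$, density, and (2.4) give $Y(g)=\Lambda$. ∎

## 8. Proof of Theorem B

### Part (i)

On $(\mathbb R/T\mathbb Z)\times S^2$, with polar distance $s\in[0,\pi]$, put
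$$g=dt^2+ds^2+B(s)^2\sin^2\!s\,d\theta^2,\qquad B=\beta_0e^{cs^2},\qquad c=\pi^{-2}\log(\beta_1/\beta_0)>0.$$
This has the required angles. Let a star denote the standard product metric, for which $B=1$. Since $B\le1$,
$$dv_g=B\,dv_*,\qquad|\nabla u|_g\ge|\nabla u|_*,\qquad BR_g=2B-2B''-4B'\cot s.$$
For a positive function $w(s)$, integration by parts gives
$$E_g(u)\ge E_*(wu)+\int\big(8(B-w^2)|\nabla u|_*^2+Vu^2\big)\,dv_*,$$
where
$$V=2(B-w^2)-2B''+8ww''+4(w^2-B)'\cot s.$$
If $w^2=B$, then $V=2B(\log B)''=4cB>0$.

Take instead $w^2=B-\eta\kappa(s)$. Here $\kappa$ is smooth, $0\le\kappa\le1$, $\kappa=0$ for $s\le1$, and $\kappa=1$ for $s\ge2$. For small $\eta>0$, independent of $T$, we have
$$V\ge2c\beta_0,\qquad w^6\ge\beta_0^2B.$$

The cylinder $\mathbb R\times S^2$ is conformal to a domain in $S^3$. Localizing in $t$ as in (4.4) therefore gives
$$E_*(wu)\ge Y_3\|wu\|_{6,*}^2-CT^{-2}\|wu\|_{2,*}^2.$$
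Also $\|wu\|_{6,*}^2\ge\beta_0^{2/3}\|u\|_{6,g}^2$. So for large $T$ there is $c'>0$ with
$$E_g(u)-\Lambda\|u\|_6^2\ge c'\Big(\|u\|_2^2+\int_{s>2}|\nabla u|^2\Big).\tag{8.1}$$

If $\beta_1=1$, replace $B$ by $B+\chi((\pi-s)/\epsilon)(1-B)$. The metric is then smooth across $s=\pi$. It changes by $O(\epsilon)$, and only where $\pi-s\le2\epsilon$. There both scalar curvatures are $O(1/(\pi-s))$.

By (2.3) and the Sobolev inequality, the left side of (8.1) changes by at most $C\epsilon^{1/3}\|u\|_{H^1(\{s>2\})}^2$. So for small $\epsilon$, (8.1) persists with a smaller constant.

By (8.1) and Lemma 2.1, $Y(g)=\Lambda$, and the infimum is not attained. ∎

Inserting (8.1) into (6.1) gives $\min J_g\ge c''\|G\|_2^2>0$. **The mass is therefore negative at every point of $\Sigma_0$**, although $Y(g)>0$ and all cone angles are less than $2\pi$.

### Part (ii)

Concentration at a regular point gives $Y(S^n_\beta)\le Y_n$. Suppose a minimizer exists. By Section 2.2 we may take it positive and continuous. Stereographic projection turns it into a function $u$ on $\mathbb R^n_\beta$ with
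$$a\int|\nabla u|^2\le Y_n\|u\|_N^2,\qquad|x|^{n-2}u\to c>0\ \text{ at infinity}.$$

For each $y$, let $u^*(\cdot,y)$ be the radially decreasing function on Euclidean $\mathbb R^2$ that is equimeasurable with $u(\cdot,y)$. This preserves the $L^N$ norm. Rearrangement contracts $L^2$ distances, so it does not increase $\int|\nabla_yu|^2$.

For $\beta>1$ the cone $C_\beta$ is nonpositively curved. It therefore satisfies Weil's isoperimetric inequality $\mathrm{Per}^2\ge4\pi\,\mathrm{Area}$. By the coarea proof of the Pólya–Szegő inequality, the Dirichlet energy on each slice does not increase.

In fact it decreases strictly. For fixed $y$ and $t\to0$, the set $\{u(\cdot,y)>t\}$ lies between discs about the vertex of radii $\rho$ and $(1+o(1))\rho$. Its perimeter is at least $2\pi\beta\rho$, and its area is $(1+o(1))\pi\beta\rho^2$. So the isoperimetric inequality is strict for all small $t$.

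Consequently $a\int_{\mathbb R^n}|\nabla u^*|^2<Y_n\|u^*\|_N^2$. This contradicts the Euclidean Sobolev inequality. ∎
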